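# Reid's general elephant conjecture for threefold Mori contractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to Z$ be a Mori contraction of a terminal threefold with $\dim Z>0$. We prove that, locally over $Z$, the general member of $|-K_X|$ is a normal surface with Du Val singularities. The cases that were open are del Pezzo fibrations, and flips, divisorial contractions and conic bundles with reducible central curve.

## 1. Introduction

Let $X$ be a complex threefold with terminal singularities. Let $f\colon X\to Z\ni o$ be the germ of a contraction with $-K_X$ ample over $Z$ and $\dim Z>0$. Reid's general elephant conjecture ([R], [P3, Conjecture 3.1]) says that if $f$ is a Mori contraction, then the general member of $|-K_X|$ has only Du Val singularities. The best previous results are the following.

* **A divisor contracted to a point.** The conjecture was proved by Kawakita [K1, K2].
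* **Fibres of dimension at most one.** It was proved for irreducible $f^{-1}(o)$ by Mori, Kollár–Mori and Mori–Prokhorov [M, KM1, MP2]. For reducible $f^{-1}(o)$ it was proved for semistable contractions [P1] and for conic bundles with singular base [MP1]. It was then proved for all germs except those of type $n\times(\mathrm{k2A})+k\times(\mathrm{k1A})$, which remained open in general [MP4, MP5].
* **Del Pezzo fibrations.** It was known only in special situations, notably when the fibre is reduced, normal and log terminal [P2].

**Theorem.** *Assume that either*

1. *all fibres of $f$ have dimension at most one, or*
2. *$Z$ is a curve and $f^{-1}(o)$ is irreducible (possibly non-normal or multiple).*

*Then the general member of $|-K_X|$ is a normal surface with Du Val singularities.*

An extremal del Pezzo fibration has irreducible fibres. Together with Kawakita's theorem, this gives:

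**Corollary.** *The general elephant conjecture holds for every threefold Mori contraction with positive-dimensional base.*

The proof does not use the classification of extremal neighbourhoods. If $|-K_X|$ is not canonical, we extract a divisor $G$ computing its canonical threshold, as in the work of Alexeev and Corti [A, C]. Then $G$ is a fixed component of the anticanonical system. After some flips, which preserve terminality, sections of $-K$ lift from $G$. Following Kawakita, we apply orbifold Riemann–Roch to $G$.

The main observation is that all correction terms in $\chi(G,-K)-\chi(G,K)$ are non-negative. This produces a section, and so a contradiction, unless $H^1(\mathcal O(G))\neq0$. That group is easy to control except for multiple fibres, which occupy §6.

**Conventions.** We work with analytic germs along $f^{-1}(o)$ and shrink $Z$ freely. The algebraic case follows. Models are projective over $Z$ unless stated otherwise, and positivity is relative to $Z$. We use the minimal model program and Kawamata–Viehweg vanishing [KM2, BCHM, F].

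On every model we put $L=-K$ and $H^i(D)=H^i(\mathcal O(D))$. For a compact effective divisor $E$ we put $\mathcal O_E(D)=\mathcal O(D)/\mathcal O(D-E)$. On a terminal threefold, $\mathbb Q$-Cartier divisorial sheaves are Cohen–Macaulay [KM2, 5.25]. Hence $H^i(\mathcal O_E(D))$ is dual to $H^{2-i}(\mathcal O_E(K+E-D))$.

It suffices to prove that $|L|$ has no fixed component and that $(X,|L|)$ is canonical. Indeed, $(X,D)$ is then plt for general $D\in|L|$, and $K_D\sim0$.

## 2. Riemann–Roch

Let $E$ be a compact effective $\mathbb Q$-Cartier divisor on a terminal threefold, and $D$ a $\mathbb Q$-Cartier Weil divisor. Reid's formula [R, §10] gives
$$\chi(\mathcal O_E(D))=\Psi(D)-\Psi(D-E),\qquad \Psi(D)=\tfrac1{12}D(D+L)(2D+L)+\tfrac1{12}Dc_2+\sum_Qc_Q(D).$$
Only the difference needs to make sense. Since the correction terms are local, the threefold need not be compact.

Here $Q$ runs over the basket. If $Q$ has type $\frac1r(1,-1,b)$ and $D\sim iK$ at $Q$, put
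$$B_Q(D)=\frac{\overline{ib}\,(r-\overline{ib})}{2r},$$
where the bar denotes the residue mod $r$. Then $c_Q(0)=0$ and $c_Q(D+K)=c_Q(D)-\frac{r^2-1}{12r}+B_Q(D)$.

**Lemma 1.**
$$\chi(\mathcal O_E)-\chi(\mathcal O_E(E))=-\tfrac12LE^2+\sum B_Q(E),\tag{1}$$
$$\chi(\mathcal O_E(L))-\chi(\mathcal O_E(E))=LE(L-E)+\sum\bigl(B_Q(E)+B_Q(L-E)-B_Q(L)\bigr).\tag{2}$$
*Every summand in (2) is non-negative.*

*Proof.* We have $\Psi(D)-\Psi(D-L)=\mathrm{const}+\frac12LD^2-\sum B_Q(D)$. Therefore
$$\chi(\mathcal O_E(D))-\chi(\mathcal O_E(D-L))=\tfrac12LE(2D-E)-\sum\bigl(B_Q(D)-B_Q(D-E)\bigr).$$
By duality $\chi(\mathcal O_E(K))=\chi(\mathcal O_E(E))$. The case $D=0$ gives (1), and adding the case $D=L$ gives (2). Finally, the function $x\mapsto\bar x(r-\bar x)$ is subadditive on $\mathbb Z/r$. ∎

**Lemma 2.** *Let $Y$ be a terminal model, isomorphic in codimension one to a terminal model $Y_1$ on which $L$ is nef and big. If $2L-E$ is nef and big on $Y$, then*
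$$\dim H^0(L)/H^0(L-E)+h^1(E)-h^1(L)\ \ge\ LE(L-E).$$

*Proof.* The higher cohomology of $\mathcal O_Y$ and of $\mathcal O(L-E)$ vanishes. Take a common log resolution $p\colon W\to Y$, $q\colon W\to Y_1$. The sheaf $p_*\mathcal O(K_W+\lceil2q^*L\rceil)$ has no higher cohomology. It is a subsheaf of $\mathcal O(L)$ with quotient of dimension at most one, so $H^2(L)=0$.

Thus $\chi(\mathcal O_E(L))=\dim H^0(L)/H^0(L-E)-h^1(L)$, while $\chi(\mathcal O_E(E))\ge-h^1(E)$. Now apply (2). ∎

Below, "flip" allows any sign of $K$.

**Lemma 3.** *Consider the flip of an extremal ray $[C]$ with $PC=0<GC$. There is $\kappa>0$ such that each product $\prod_{i=1}^3(\alpha_iP+c_iG)$ decreases by $c_1c_2c_3\kappa$.*

*Proof.* Let $p,q$ be the projections from the normalized graph. Then $p^*P=q^*P$, and $N=q^*G-p^*G$ is nonzero, effective and exceptional. Expanding gives the formula with $\kappa=N\cdot p^*G\cdot(-q^*G)$. This is positive because each component of $N$ is finite over the product of a flipping curve and a flipped curve. ∎

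## 3. The model attached to a non-canonical system

**Proposition 4.** *Let $M\sim_{\mathbb Q}L$ be a linear system on $X$ without fixed components. Suppose that $(X,M)$ is canonical outside $f^{-1}(o)$ but is not canonical.*

*Then there is a birational morphism $g\colon X'\to X$, with $X'$ $\mathbb Q$-factorial, that has exactly one exceptional divisor $G$. The divisor $G$ is compact, $-G$ is $g$-nef, and $\mu=\operatorname{ord}_GM$ exceeds the discrepancy $a>0$ of $G$.*

*Put $P_u=g^*L-uG$. For every rational $\theta\in(0,\mu-a]$ there is a sequence of flips $X'\dashrightarrow Y$, each of curves $C$ with $GC>0$ and $P_uC=0$ for some $0<u<a+\theta/2$, with the following properties.*

* (a) *$Y$ is terminal, and $2L-\theta G$ is nef and big on $Y$. Moreover $Y$ is isomorphic in codimension one to a terminal model with $L$ nef and big.*
* (b) *$-G^2$ is numerically a nonzero effective cycle, and $LG(L-\theta G)>0$ on $Y$.*
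* (c) *Let $\Delta\sim_{\mathbb Q}L$ be effective on $X$, with $\operatorname{ord}_G\Delta\ge a+\theta/2$. Then every flipping curve lies in the strict transform of $\Delta$. In particular, $X\dashrightarrow Y$ is a local isomorphism outside $\Delta\cup\operatorname{Sing}X$.*

*Proof.* Let $c<1$ be the canonical threshold of $M$. The pair $(X,cM)$ has finitely many crepant exceptional divisors $G_i$, all over $o$.

The valuations $w_i=\operatorname{ord}_{G_i}/a(G_i,X)$ are distinct. So they take distinct values on a suitable product $\mathfrak a$ of their valuation ideals. Let $\mathcal H$ be the linear system of sections of $\mathfrak a\otimes\mathcal O(NL)$, with $N$ large and divisible.

For small $\delta>0$, let $c'$ be the canonical threshold of $M$ with respect to $(X,\delta\mathcal H)$. On a fixed log resolution one sees that $c'$ is computed by exactly one divisor, namely the $G=G_i$ maximizing $w_i(\mathfrak a)$. Put
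$$\Lambda=c'M+\delta\mathcal H+(1-c'-\delta N)L,$$
where each term is represented by many general members with small coefficients. Then $K_X+\Lambda\sim_{\mathbb Q}0$. The divisor $G$ has discrepancy $0$ for this pair, and every other exceptional divisor has positive discrepancy.

Extract $G$ on a $\mathbb Q$-factorial model $X'$. This model is of Fano type over $Z$. Since the pair is numerically trivial, its discrepancies are unchanged by small modifications. Hence *every $\mathbb Q$-factorial small modification of $X'$ is terminal*. After flips over $X$ we may assume that $-G$ is $g$-nef.

For $0\le u<\mu$ the class $P_u$ is big and movable, because $P_0$ is nef and big and $P_\mu$ is the transform of $M$. Put $u_0=a+\theta/2$ and run the $P_{u_0}$-MMP with scaling of $P_0$. It consists of flips as stated. For each $u\le u_0$ it passes through a model on which $P_u$ is nef. Since $P_a=L$ and $2P_{u_0}=2L-\theta G$, this proves (a). The transform of $\Delta$ is negative on each flipping curve, which proves (c).

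The divisor of a function on $Z$ vanishing at $o$ is connected, and its support strictly contains $G$. This gives the first claim of (b) on every model.

Put $p(u)=P_u^2G$ and $w(u)=-P_uG^2\ge0$, computed on the model where $P_u$ is nef. By Lemma 3 these functions are continuous, $p'=2w$, and $w'=G^3$ is non-increasing. Also $p(0)=0$. For small $u>0$ we have $p(u)>0$, since $-G$ is $g$-nef and $G$ is the only exceptional divisor. So $p(u_0)>0$, and the concavity of $w$ gives
$$p(u_0)\ge u_0w(u_0)\ge u_0^2G^3\quad\text{on }Y.$$
Therefore
$$LG(L-\theta G)=p(u_0)-\frac{\theta^2}4G^3\ge p(u_0)\Bigl(1-\frac{\theta^2}{4u_0^2}\Bigr)>0.\qquad∎$$

If $M=|L|$, then $\mu-a$ is an integer, so we may take $\theta=1$. Then $H^0(Y,L-G)=H^0(Y,L)=H^0(X,L)$, and Lemma 2 gives
$$h^1(Y,G)>h^1(Y,L).\tag{3}$$

## 4. Proof of part 1

Conic bundles over a singular base are covered by [MP1]. So we assume that $Z$ is a threefold or a smooth surface.

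Outside $f^{-1}(o)$ the threefold $X$ is smooth. There $L$ is relatively generated, because $R^1f_*\mathcal O_X=0$ and the fibres have dimension at most one [V, Lemma 3.4.4]. Thus $|L|$ has no fixed component. If it is not canonical, we obtain $Y$ satisfying (3).

Let $U=X\setminus f^{-1}(o)$, which is also open in $Y$. The module $H^1(Y,G)$ has finite length. A class in it that dies on $U$ therefore comes from a section of $\mathcal O_{kG}((k+1)G)$ for some $k$. By Proposition 4(b), these sheaves have no sections. Hence $H^1(Y,G)$ embeds in $H^1(U,\mathcal O)=H^1(Z\setminus o,\mathcal O)$.

If $\dim Z=3$, then $Z$ has rational singularities and so is Cohen–Macaulay. The last group vanishes, contradicting (3).

If $Z$ is a smooth surface, then $f_*\mathcal O(L)$ is reflexive, hence free. Let $s$ be a member of a basis. Multiplication by $s$ embeds $H^1(U,\mathcal O)$ in $H^1(U,L)$. Since $s\in H^0(Y,L-G)$, it also embeds $H^1(Y,G)$ in $H^1(Y,L)$. This again contradicts (3). ∎

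## 5. Del Pezzo fibrations

From now on $Z$ is a disc with coordinate $t$, and $d$ is the degree of the general fibre. We write $X_o,Y_o$ for the central fibres.

By vanishing, $|L|$ restricts to the complete anticanonical system on each fibre. Its base locus outside $X_o$ is therefore empty, or is a section along which the general member is smooth. So $|L|$ is canonical outside $X_o$.

**Lemma 5.** *Let $Y$ be as in Proposition 4, and let $0\le E\le\rho Y_o$ with $\rho\in\mathbb Q$. Every class in $H^1(E)$ comes from $H^0(\mathcal O_N(E+N))$ for some $N\ge0$ with $E+N\le\rho Y_o$.*

*Proof.* The class is killed by a power of $t$. Choose a minimal compact $N\ge0$ such that it dies in $H^1(E+N)$. It comes from some $\sigma\in H^0(\mathcal O_N(E+N))$. By minimality, $\sigma$ is nonzero on each component $\Theta$ of $N$. Thus $(E+N)\Theta H\ge0$ for $H$ ample.

Let $\rho'$ be minimal with $E+N\le\rho'Y_o$, and suppose $\rho'>\rho$. The components along which equality holds lie in $N$. If such a component $\Theta$ met a component with strict inequality, we would get $(E+N)\Theta H<0$. Hence $E+N=\rho'Y_o$, and $N$ has full support.

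Write $\rho'=p/q$ in lowest terms. The cover given by $t^{1/q}$ is étale in codimension one, and $\sigma$ splits it over the reduced fibre minus a finite set. The fibre of this cover is connected and Cohen–Macaulay, so removing a finite set cannot disconnect it. Thus $q=1$. Subtracting a multiple of $t^{-p}$ from $\sigma$ now contradicts the minimality of $N$. ∎

Suppose $X_o=mF$ with $F$ prime. Put
$$M_j=|L-jF|,\qquad V_j=H^0(\mathcal O_F(L-jF)),\qquad e_j=\dim V_j.$$
All elements of $V_j$ lift to $X$. The number $e_j$ depends only on $j$ mod $m$, and $e_0+\dots+e_{m-1}=d+1$.

**Proposition 6.** *Let $j=0$, or let $j=1<m$ and assume $e_0=d/m$. Suppose that $e_j>0$ and that $M_j$ is not canonical. Take $G$ from Proposition 4 and put*
$$\nu=\operatorname{ord}_GF\in\tfrac1m\mathbb Z_{>0},\qquad n=\lfloor j\nu\rfloor+1,\qquad\theta=n-j\nu.$$
*On the corresponding model $Y$, let $F_Y$ be the transform of $F$ and let $E=jF_Y+nG$. Then $h^1(E)>h^1(L)$, and there is $k\ge1$ with*
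$$j+k\le n/\nu,\qquad j+k<m,\qquad H^0(\mathcal O_{F_Y}(E+kF_Y))\ne0,\qquad e_j\le e_{-k}.$$

*Proof.* The number $\mu-a+j\nu$ is an integer greater than $j\nu$, so $\theta\le\mu-a$. Hence $H^0(Y,L-E)=H^0(X,L-jF)$, and
$$\dim H^0(L)/H^0(L-E)\le jd/m.$$
Since $E=\frac jmY_o+\theta G$, Proposition 4(b) gives $LE(L-E)>jd/m$. Lemma 2 now gives $h^1(E)>h^1(L)$.

For a divisor $D$, put $\Pi_k(D)=H^0(\mathcal O_{kF_Y}(D+kF_Y))$. These spaces increase with $k$, and $\operatorname{gr}_k\Pi(D)$ embeds in $H^0(\mathcal O_{F_Y}(D+kF_Y))$.

By Lemma 5, $H^1(E)$ is spanned by the $\Pi_k(E)$ with $j+k\le n/\nu$. In this range, $j+k\ge m$ forces $E+kF_Y=Y_o$. In that case we can lower $k$ by subtracting a multiple of $1/t$. So it suffices to use those $k$ that also satisfy $j+k<m$.

Put $u_k=\dim\operatorname{gr}_k\Pi(E)$ and
$$h_k=\dim H^0(L+kF_Y)/H^0(L+(k-1)F_Y)\le e_{-k}.$$
Summing over our range of $k$, we have
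$$h^1(E)\le\sum u_k,\qquad h^1(L)\ge\sum\bigl(\dim\operatorname{gr}_k\Pi(L)-h_k\bigr),$$
and all summands are non-negative.

Multiplication by $H^0(L-E)$ gives a bilinear map $\operatorname{gr}_k\Pi(E)\times V_j\to\operatorname{gr}_k\Pi(L)$. It has no zero divisors, because $F_Y$ is integral. By Hopf's lemma on complex bilinear maps, $\dim\operatorname{gr}_k\Pi(L)\ge u_k+e_j-1$ whenever $u_k>0$. If $e_j>e_{-k}$ for all such $k$, then $h^1(L)\ge h^1(E)$, a contradiction. ∎

For $m=1$ there is no admissible $k$. **This proves part 2 for reduced fibres.** We also need a version for reducible fibres.

**Proposition 7.** *Suppose that $X_o$ is reduced, and that $|L|$ has no fixed component but is not canonical. Put $V=H^0(\mathcal O_{X_o}(L))$. Then $X_o=F^{(1)}+\dots+F^{(c)}$, with $c\ge2$ and nonzero effective divisors $F^{(i)}$, such that*
$$\sum\dim V|_{F^{(i)}}<\dim V+c-1.$$

*Proof.* Write $Y_o=F_Y+\nu G$. By (3) and Lemma 5, $\nu=1$ and $h^1(L)<h^1(G)\le c-1$, where $c$ is the number of connected components of $F_Y$. Let the $F^{(i)}$ be their images on $X$.

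The space $H^0(\mathcal O_{F_Y}(L+F_Y))\cong H^0(\mathcal O_{F_Y}(L-G))$ contains $\bigoplus V|_{F^{(i)}}$. The kernel of its map to $H^1(L)$ is $V$. ∎

## 6. Multiple fibres

Let $m\ge2$. Call a point of $X$ *special* if $F$ is not Cartier there.

### 6.1. Numerical types

By vanishing, $\chi(\mathcal O_F(jF))$ is $1$ if $m\mid j$ and $0$ otherwise. Riemann–Roch then gives
$$\sum B_Q(nF)=1,\qquad\sum c_Q(nF)=-n/m\qquad(0<n<m).$$
The possible baskets at which $F$ is not Cartier are the solutions of these equations. They were listed by Mori and Prokhorov [MP3, Theorem 1.1], and appear in the table. The last column follows from (2), which reads
$$e_0+\dots+e_{n-1}=\frac{nd}m+1+\sum\bigl(B_Q(L-nF)-B_Q(L)\bigr).$$

| Class | $m$ | Indices $r$ | Local class of $F$ | $(e_j-d/m)_{0\le j<m}$ |
|---|---|---|---|---|
| A | $2,3,4,5,6$ | $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(5,5)$, $(2,3,6)$ | $-K$ | $(0,1,0,\dots,0)$ |
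| B | $2$ | $(4,4)$, $(2,6)$ | $\frac r2K$ | $(1,0)$ |
| B | $2$ | $(8)$, $b=\pm1$ | $4K$ | $(\frac32,-\frac12)$ |
| B | $3$ | $(3,6)$ | $4K$ | $(1,0,0)$ |
| B′ | $3$ | $(9)$, $b=\pm2$ | $3K$ | $(\frac23,\frac23,-\frac13)$ |
| C | $2$ | $(2,2,4)$ | $\frac r2K$ | $(\frac12,\frac12)$ |
| C | $2$ | $(8)$, $b=\pm3$ | $4K$ | $(\frac12,\frac12)$ |
| C | $3$ | $(9)$, $b=\pm4$ | $6K$ | $(\frac13,\frac13,\frac13)$ |

In type $(5,5)$ the two points have $b=\pm1$ and $b=\pm2$.

In all cases $e_0>0$, so $M_0$ has no fixed component. **Assume for contradiction that $M_0$ is not canonical.** Take $G$, $\nu$, $Y$ and $k$ from Proposition 6 with $j=0$. Then $\nu\le1/k\le1$ and $e_0\le e_{-k}$. If $\nu<1$, the centre of $G$ is a special point.

* **Class B** is impossible, since $e_0>e_{-k}$.
* **Class B′.** Here $e_0\le e_{-k}$ forces $k=2$, so $\nu=\frac13$. By Kawamata's theorem [Ka1], $G$ is the weighted blow-up of discrepancy $a=\frac19$ at the special point. But $F-3K$ is Cartier there, so $\nu+3a\in\mathbb Z$. This is a contradiction.
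* **Class A.** Proposition 6 with $j=1$ shows that $M_1$ is canonical. Since $F+M_1\subset M_0$, we get $a+1\le\operatorname{ord}_GM_0\le a+\nu$. Hence $\nu=1$.

Only classes A and C remain.

### 6.2. The cyclic cover

Let $\tilde X$ be the normalization of the base change $t=\tau^m$. It is a terminal del Pezzo fibration with reduced fibre $\tilde F$. The group $\mu_m=\langle\iota\rangle$ acts freely except over the special points, and permutes the components of $\tilde F$ transitively. The space $V=H^0(\mathcal O_{\tilde F}(L))$ is the sum of the eigenspaces $V_j$.

Suppose in this subsection that $\tilde F=F_1+\dots+F_m$ has $m$ components. Then:

$(\ast)$ At a point with nontrivial stabilizer, the $F_i$ are not all Cartier.

Otherwise $\tau$ would be a unit times a product of norms from the stabilizer, and the stabilizer would fix $\tau$.

Put $\lambda=\sum_{i\ne1}L\cdot(F_1\cdot F_i)>0$, where $F_1\cdot F_i$ is the intersection cycle, computed on the smooth locus. Let $W\subset V$ be the space of sections vanishing on $F_2+\dots+F_m$.

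**Lemma 8.** *We have $m\le3$. If $\dim W\ge d/m$, then $m=2$ and $\lambda=d/2$. In that case the type is either $(2,2,2,2)$ with $d=2$, or $(2,2,4)$ with $d=1$.*

*Proof.* The basket of a terminal point consists of equal points, or has indices $(4,2,\dots,2)$. So for $m\ge4$ some special point has a one-element basket. Then $\tilde X$ is smooth over it, contradicting $(\ast)$. Now assume $\dim W\ge d/m$.

*Step 1: an upper bound for $\lambda$.* On a small $\mathbb Q$-factorialization of $\tilde X$, run the $(2L+F_1)$-MMP with scaling of $L$. No divisor is contracted, because $W\neq0$. Each flipping curve satisfies $F_1C<0$ and $(L+uF_1)C=0$ with $0\le u<\frac12$. Thus $KC\le0$, and terminality is preserved.

The number $LF_1(L+F_1)$ starts at $d/m-\lambda$. By Lemma 3 it decreases by $u(1-u)\kappa\ge0$ at each step. Apply Lemma 2 on the final model to $E=\tilde F-F_1$, noting that $H^1(E)=H^1(-F_1)=0$. We obtain $d+1-\dim W\ge d-d/m+\lambda$. Hence $\lambda\le1$. In class C we have $m\mid d+1$, so $\lambda\le1-1/m$.

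*Step 2: a formula for $\lambda$.* Choose a small analytic modification $X^\flat\to\tilde X$ on which all $F_i$ are $\mathbb Q$-Cartier. We choose it equivariantly away from the fixed points, and with $F_1$ nef over the fixed points. It need not be projective.

Let $E$ be a nonempty proper sum of the $F_i$. Both $E$ and $\tilde F-E$ are connected. So $\chi(\mathcal O_E)\le1$ and $H^1(E)=H^1(E-\tilde F)=0$. The left side of (1) is thus at most $1$, and the right side is positive. Therefore
$$\chi(\mathcal O_E)=1,\qquad\lambda=2-\sum2B_Q(F_1).\tag{4}$$

A free orbit of basket points contributes $\sum_i2B_Q(F_i)$ to the sum in (4). Since $\sum F_i\sim0$, this contribution is $0$ or at least $1$. It would be at least $2$ if three of the $F_i$ were non-Cartier at $Q$, so that does not occur.

The Hodge index theorem on $F_1$ gives
$$\lambda^2\ge\frac dm\,F_1^3.\tag{5}$$
Flopping an $F_1$-negative curve strictly increases $F_1^3$, by Lemma 3. Over a Gorenstein point the increase is an integer. Compare $X^\flat$ with its translates under $\iota$. We find $F_1^3\ge F_i^3$ on $X^\flat$, with difference at least $1$ if $F_i$ is not nef over some Gorenstein fixed point. By $(\ast)$, some $F_i$ is not nef over each such point.

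*Step 3: $m=2$.* Here $F_2^3=-F_1^3$.

* In type $(8)$, the fixed point has index $4$, and $F_1\sim F_2\sim2K$ there by $(\ast)$. Then (4) gives $\lambda=1$, contradicting Step 1.
* In type $(2,2,4)$, there is a Gorenstein fixed point, so $F_1^3\ge\frac12$. By (5) and Step 1, $d=1$ and $\lambda=\frac12$.
* In type $(2,2,2,2)$, all fixed points are Gorenstein. The fractional contributions of conjugate non-Gorenstein points to $F_1^3=-F_1\cdot(F_1\cdot F_2)$ cancel. So $F_1^3$ is a positive integer. By (5) and Step 1, $d=2$ and $\lambda=1$.

*Step 4: $m=3$.* By (4) and Riemann–Roch,
$$1=\sum\chi(\mathcal O_{F_i})-\sum_{i<j}\chi(\mathcal O_{F_i+F_j})+\chi(\mathcal O_{\tilde F})=F_1F_2F_3+\sum_{Q,i}\bigl(c_Q(F_i)-c_Q(-F_i)\bigr).$$
At a non-fixed $Q$, the classes of the $F_i$ are $v,-v,0$, so the local term vanishes. Also $\sum F_i^3=3F_1F_2F_3$.

* In type $(3,3,3)$ we get $F_1F_2F_3=1$, so $F_1^3>1$. Since $d\ge3$, (5) gives $\lambda>1$.
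* In type $(9)$ the fixed point has index $3$ and local term $\pm\frac13$. So $F_1^3\ge\frac23$, and (5) gives $\lambda>\frac13$. By (4), $\lambda=\frac43$.

Both conclusions contradict Step 1. ∎

### 6.3. Elephants on the cover in class C

Say that $V$ *splits* if $\tilde F$ has $m$ components and $V=\bigoplus V|_{F_i}$.

If $(\tilde X,|L|)$ is not canonical, then $V$ splits. This follows from Proposition 7: use the symmetry when $c=2$, and use $3\mid d+1$ when $c=3$. If $V$ splits, then $\dim W=(d+1)/m$. By Lemma 8, this can happen only in type $(2,2,4)$, with $d=1$ and $\lambda=\frac12$.

Suppose that $V$ does not split. Let $D\in|L|$ be general on $\tilde X$, and put $\Phi=D\cap\tilde F$. The surface $D$ is Du Val with $K_D\sim0$. So the central fibre of its minimal resolution is a non-multiple Kodaira fibre.

We call the exceptional set over a point of $D$ its *cluster*. A *base curve* is a compact curve in the base locus of $|L|$ on $\tilde X$. We use two facts.

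* (E1) Every multiple component of $\Phi$ is a base curve, by Bertini's theorem.
* (E2) $\Phi$ is not a reduced union of base curves. Otherwise all sections of $L|_D$, which lift to $\tilde X$, would be divisible by $\tau$.

**Lemma 9.** *In types $(8)$ and $(9)$, write the special point as $P=\frac1r(1,-1,b)$, with coordinates $x,y,z$. Some section of $L$ on $X$ contains the monomial $z$ at $P$. Consequently $\nu=1$.*

*Proof.* Put $r'=r/m$. Exchanging $x$ and $y$ if necessary, we may assume $(r,b)=(8,3)$ or $(9,5)$. The unique fixed point of $\tilde X$ is $\tilde P=\frac1{r'}(1,-1,-1)$. The linear parts at $\tilde P$ of sections of $L$ lie in $\langle y,z\rangle$.

Suppose that no invariant section contains $z$. Then no section on $\tilde X$ does. Since $|L|$ is canonical at the weighted blow-up of discrepancy $1/r'$, the general section has a linear term, which must be $y$. So $(D,\tilde P)=\mathbb C^2_{x,z}/\mu_{r'}$ has type $A_{r'-1}$.

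We claim that no base curve $\Gamma$ passes through $\tilde P$. If $\Gamma$ met the cluster twice, then $\Phi=\Gamma$, contradicting (E2). So $\Gamma$ is rational and has one branch at $\tilde P$. It is not $\iota$-invariant, because $\iota$ would have two fixed points on its normalization.

The curve $\Gamma$ meets an end of the cluster exactly when its preimage in $\mathbb C^3$ is smooth. The end is then determined by the tangent line, which is the $x$-axis or the $z$-axis. Hence the $m$ conjugates of $\Gamma$ meet the same curve of the cluster. There are two cases.

* If $m=3$, or if this curve is the middle one of $A_3$, it has four neighbours. The fibre is then $I_0^*$, and we contradict (E2).
* Otherwise $m=2$ and the curve is an end. Its coordinate, $z/x^3$ or $x/z^3$, is $\mu_8$-invariant. So $\Gamma$ and $\iota\Gamma$ meet it at the same point. This is impossible in a Kodaira fibre with at least four components.

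This proves the claim.

On the minimal resolution, write the pull-back of $|L|_D|$ as $R+\Xi$. Here $\Xi$ is a compact $\mathbb Q$-divisor and $R$ has no compact fixed curve. By the claim, the part $\Xi_0$ of $\Xi$ over $\tilde P$ is disjoint from the rest. Let $\xi\le\Xi_0$ be the exceptional part of the pull-back of $\{z=0\}$.

Put $N=\Xi_0-\xi$. The divisor $R+N$ is integral, nef and big, and has the same sections as $R$. Vanishing for $R$ and $R+N$ gives
$$0=\chi(\mathcal O_N(R+N))=(R+N)N-\tfrac12N^2.$$
Hence $N=0$. But then the general section contains $z$, a contradiction.

A section containing $z$ defines an $A_{r-1}$ singularity at $P$. So $M_0$ is canonical at $P$, and the centre of $G$ is not $P$. Thus $\nu=1$. ∎

### 6.4. The case $\nu=1$ is impossible

By Proposition 6 and Lemma 5, the space $H^0(\mathcal O_{F_Y}(F_Y+G))$ is spanned by some $\varphi\ne0$, and $h^1(Y,L)<h^1(Y,G)\le1$. Thus $H^1(Y,L)=0$.

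The section $\varphi$ splits the cyclic cover over $F_Y$, away from a finite set. So $\tilde F=F_1+\dots+F_m$, with $m\le3$ by Lemma 8. Moreover, $X\dashrightarrow Y$ is not an isomorphism along the image of any curve in $F_i\cap F_j$, $i\neq j$.

Let $s\in H^0(X,L)$ be nonzero on $F$. Since $H^1(Y,L)=0$, the product $\varphi s$ lifts to $H^0(Y,L+F_Y)$. Multiplying the lift by $\tau$ gives an eigensection $s'$ of $L$ on $\tilde X$, of order at least $a+1$ over $G$. After scaling, $s'=\zeta^is$ on $F_i$, where $\zeta$ is a primitive $m$-th root of unity.

The section
$$v=(s'^m-s^m)/\tau$$
of $mL$ is regular and nonzero. Its divisor descends to $X$ and has order at least $m(a+1)-1\ge m(a+\frac12)$ along $G$. By Proposition 4(c),
$$v\text{ vanishes on every curve in }F_i\cap F_j.\tag{6}$$

**The case $m=2$.** One of $s'\pm s$ vanishes on $F_2$ and is a nonzero multiple of $s$ on $F_1$. So $\dim W\ge e_0\ge d/2$, and Lemma 8 gives $\lambda=d/2$.

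The divisors of $s'\pm s$ are $F_2+D_1$ and $F_1+D_2$, with $F_i\not\subset D_i$. Since $LD_iF_i=d/2-\lambda=0$, the set $D_i\cap F_i$ contains no curve. As $\operatorname{div}v=D_1+D_2$, this contradicts (6).

**Type $(9)$.** Choose $s$ as in Lemma 9. In the index-one cover of $\tilde P$, each $s'-\zeta^is$ defines a smooth surface, which must be $F_i$. So $v(\tilde P)\ne0$. But $F_1\cap F_2$ contains a curve through $\tilde P$, contradicting (6).

**Type $(3,3,3)$.** Let $S\in M_1$ be general, so that $(X,S)$ is canonical. At a special point $S$ is Cartier, and there is a divisor of discrepancy $\frac13$ over the point [Ka2]. So $S$ misses the special points.

Hence $S$ is a Du Val elliptic surface with $K_S\sim-F|_S$ and central fibre $3F|_S$. By Kodaira's classification and the canonical bundle formula, this fibre has type ${}_3I_n$. So the preimage $\tilde S$ of $S$ meets $\tilde F$ in a reduced curve with at most two branches at each point. Since $\tilde S$ is ample, $F_1\cap F_2\cap F_3$ contains no curve.

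Consider the rational section of $\mathcal O_{\tilde F}(L)$ that equals $s$ on $F_1$ and $0$ on $F_2+F_3$. At the generic point of any curve, it is a linear combination of $s$ and $s'$. It is therefore regular, as the sheaf is Cohen–Macaulay. Thus $\dim W\ge e_0=d/3$, contradicting Lemma 8.

### 6.5. The remaining case: type $(2,2,4)$ with $\nu=\frac12$

The fixed points of $\iota$ have index $1$ or $2$, and both indices occur. Let $\tilde G$ be the divisor over $\tilde X$ lying above $G$. Its centre is a fixed point $\tilde P$, and the cover is ramified along it. Write $\operatorname{ord}$ for $\operatorname{ord}_{\tilde G}$. The discrepancy of $\tilde G$ is $\tilde a=2a+1>1$, and
$$\operatorname{ord}\tau=1,\qquad\operatorname{ord}s\ge\tilde a\ \text{ for }s\in H^0(\tilde X,L),\qquad\operatorname{ord}s\ge\tilde a+1\ \text{ for invariant }s.\tag{7}$$

#### $V$ splits

Here $d=1$ and $\lambda=\frac12$. Choose sections $s_1,s_2$ with divisors $F_2+D_1$ and $F_1+D_2$, where $F_i\not\subset D_i$. Write $s_1s_2=\tau v$. As above, $D_i\cap F_i$ contains no curve. So $\operatorname{div}v$ meets $\Gamma=F_1\cdot F_2$ properly, with total multiplicity $2\lambda=1$.

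All fixed points lie on $\Gamma$. The section $v$ vanishes at $\tilde P$ by (7), and at every Gorenstein fixed point by $(\ast)$. Hence $\tilde P$ is Gorenstein, the local intersection number there is $1$, and $\Gamma$ is reduced and irreducible.

The general surface $D=\{s_1=cs_2\}$ is therefore normal, with $D\cdot\tilde F=2\Gamma$. Near $\tilde P$ it is a double cover of the $(\tau,v)$-plane, on which $cs_2^2=\tau v$. So its local ring is $\mathbb C\{\tau,v\}[s_2]$. It follows that $(\tilde X,\tilde P)$ is the ordinary double point $s_1s_2=\tau v$.

The divisor of $s_1s_2$ is the toric boundary of this point, which is log canonical. By (7), $2\tilde a\le\tilde a+1$, a contradiction.

#### $V$ does not split

First, a base curve passes through $\tilde P$. If $X'\dashrightarrow Y$ involves a flip, the first flipping curve provides one, by Proposition 4(c) applied to $M_0$ and $M_1$. If there is no flip, then $-G$ is $g$-nef on $Y$, so $R^1g_*\mathcal O(K)=R^2g_*\mathcal O(K-G)=0$. Then $H^1(G)\cong H^1(\mathcal O_G(K))^*=0$, contradicting (3).

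Let $\Sigma$ be the compact fixed part of $|L|_D|$, and $\Sigma'$ its connected component through $\tilde P$. On $D$ the divisor $L-\Sigma$ is nef and big, so $H^0(\mathcal O_\Sigma(L))=0$. We claim also that
$$H^1(\mathcal O_\Sigma(K_{\tilde X}))=0.\tag{8}$$

Let $\mathcal K$ be the kernel of $\omega_{\tilde X}\to\mathcal O_\Sigma(K_{\tilde X})$, and put $U=\tilde X\setminus\Sigma$. The dual of the group in (8) is $\operatorname{Ext}^1(\mathcal K,\omega)\subset H^1(U,\mathcal O)$. It is annihilated by every $s\in H^0(L)$, because $s\colon\mathcal O(2K)\to\omega$ factors through $\mathcal K$ and $H^1(L)=0$.

If it is nonzero, it contains a nonzero class killed by $\tau$. This class is the coboundary of a nonconstant function $\psi$ on $\tilde F\cap U$, and $\psi V\subset V$. So $\psi$ is algebraic over $\mathbb C$, hence constant on each component of $\tilde F$. Then $V$ splits, a contradiction. This proves (8).

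If $2L$ were Cartier along $\Sigma'$, we would have
$$0\ge\chi(\mathcal O_{\Sigma'}(L))=\chi(\mathcal O_{\Sigma'}(K_{\tilde X}))+2L\Sigma'>0.$$
So $\Sigma'$ contains points $Q\ne\iota Q$ of index at least $3$. The local class of $L|_D$ has order equal to the index. Hence both clusters have at least two curves.

The general members $D$ form a connected $\iota$-invariant family. So $\iota$ induces an automorphism $\alpha$ of the dual graph of the Kodaira fibre. It exchanges these two clusters, preserves the cluster of $\tilde P$, and acts on base curves as $\iota$ does. The fibre therefore has type $I_n^*$, $III^*$, $IV^*$ or $I_n$.

**Types $I_n^*$ and $III^*$.** Here $\alpha$ reverses the chain of multiplicity-two curves of $I_n^*$, or the long chain of $III^*$. An invariant cluster, being disjoint from the exchanged ones, is a chain of curves of multiplicity at least two. If $D$ is smooth at $\tilde P$, a base curve through $\tilde P$ likewise has multiplicity at least two.

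In both cases $\tau|_D\in\mathfrak m_{D,\tilde P}^2$. The ideal of $D$ has order at least $\tilde a>1$ along $\tilde G$. So $\operatorname{ord}\tau>1$, contradicting (7).

**Type $IV^*$.** The exchanged clusters are two whole arms. The fixed point of index $2$ has as its cluster a single curve of the third arm. The central curve $\Gamma$ is a base curve by (E1).

If that cluster is adjacent to $\Gamma$, then $\Gamma$ contains points of indices $3,3,2$. So $\deg\mathcal O_\Gamma(K_{\tilde X})<-\frac13-\frac13-\frac12$, and this degree is at most $-2$.

Otherwise $\Gamma$ meets the multiplicity-two curve $\Gamma'$ of that arm at a Gorenstein point, and $\Gamma'$ is also a base curve. The restrictions of $K_{\tilde X}$ to $\Gamma$ and $\Gamma'$ have no sections, so $H^1(\mathcal O_{\Gamma+\Gamma'}(K_{\tilde X}))\ne0$.

Both cases contradict (8).

**Type $I_n$.** Each component of $\Phi$ contains at most two singular points of $\Phi$. These include its non-Gorenstein points and its intersections with other base curves.

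Suppose that $\tilde P$ is singular on $\Phi$ and that $\iota$ preserves each branch of $\Sigma$ there. Moving along $\Sigma'$, we find that $\iota$ fixes $Q$, which is false. So either $\Phi$ is smooth at $\tilde P$, or its two branches there are base curves exchanged by $\iota$.

Let $s$ define $D$. Pass to the index-one cover at $\tilde P$, and lift $\iota$ to it. The curve $\{s=\tau=0\}$ is invariant, and is smooth or nodal. Its dualizing sheaf is generated by the residue of $1/(s\tau)$. In both cases $\iota$ acts by $-1$ on the fibre of this sheaf at the origin.

Write $\iota^*s\equiv\beta s\pmod\tau$, with $\beta$ a unit. Since $\iota^*\tau=-\tau$, the action on the residue shows that $\beta=1$ at the origin. So the invariant section $s_0=s+\iota^*s$ cuts out the same curve on $\tilde F$.

By inversion of adjunction, $(\tilde X,\operatorname{div}s_0+\tilde F)$ is log canonical at $\tilde P$. Thus $\operatorname{ord}s_0+1\le\tilde a+1$, contradicting (7).

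All cases lead to a contradiction. So $M_0$ is canonical, and the Theorem is proved. ∎
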